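# Ruan's hyperkähler resolution conjecture and the Hochschild cohomology of symplectic orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ruan's cohomological hyperkähler resolution conjecture: the cohomology ring of any symplectic resolution of a holomorphic symplectic orbifold is isomorphic to the Chen–Ruan ring. We also identify the Chen–Ruan ring with the Hochschild cohomology of a holomorphic quantization of the orbifold, as conjectured by Ginzburg and Kaledin. In the compact Kähler case we identify it with the Hochschild cohomology of the orbifold itself, as conjectured by Negron and Schedler.

## 1. Results

Let $\mathcal X$ be a connected effective complex orbifold of dimension $d$ with a holomorphic symplectic form, and let $\rho:\mathcal X\to X$ be its coarse space. We use the analytic topology. A *symplectic resolution* is a proper bimeromorphic map $\pi:Y\to X$ from a complex manifold to which the form extends as a symplectic form.

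Let $I$ be the inertia orbifold of pairs $(x,g)$, with projection $q:I\to X$. Let $I_2$ be the orbifold of triples $(x,g,h)$, with maps $e_1,e_2,e_3:I_2\to I$ given by $g,h,gh$. Write $2\ell(g)$ for the codimension of the fixed locus of $g$.

Put $\Gamma=\langle g,h\rangle$, and let $C\to\mathbb P^1$ be the $\Gamma$-cover with monodromies $g,h,(gh)^{-1}$. The obstruction bundle on $I_2$ and its rank are
$$\mathsf{Ob}=(T\mathcal X\otimes H^1(C,\mathcal O_C))^\Gamma,\qquad r(g,h)=\ell(g)+\ell(h)+\ell(gh)-\operatorname{codim}(T_x\mathcal X)^\Gamma .$$
For a field $F$ of characteristic zero, the formulas
$$\mathcal{CR}_F=q_*F_I[-2\ell],\qquad a\cdot b=e_{3*}\big(e_1^*a\cup e_2^*b\cup e(\mathsf{Ob})\big)\tag{1}$$
define an algebra object in the derived category of sheaves on $X$. Its hypercohomology is the Chen–Ruan ring $H^*_{CR}(\mathcal X,F)$ [CR, FG].

**Theorem A.** For every symplectic resolution $\pi:Y\to X$ there is an isomorphism of algebra objects $R\pi_*\mathbb C_Y\cong\mathcal{CR}_{\mathbb C}$. In particular,
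$$H^*(Y,\mathbb C)\cong H^*_{CR}(\mathcal X,\mathbb C)$$
as graded $H^*(X,\mathbb C)$-algebras.

This proves Ruan's conjecture ([Ru]; see also [FTV, Conjecture 1.1]). Indeed, if an orbifold with local groups in $SL_d$ has a hyperkähler crepant resolution, the symplectic form extends over the orbifold charts by Hartogs' theorem. We do not assume that $\mathcal X$ is compact, projective or a global quotient.

Put $k_0=\mathbb C[[\hbar]]$ and $k=\mathbb C((\hbar))$. Quantizations $\mathcal A$ and their Hochschild complexes $\mathcal{HH}(\mathcal A)$ over $k$ are defined in §2.

**Theorem B.** For every quantization $\mathcal A$ of $\mathcal X$ there is an isomorphism of algebra objects $\mathcal{HH}(\mathcal A)\cong\mathcal{CR}_k$.

**Theorem C.** If $\mathcal X$ is compact Kähler, then $HH^*(\mathcal X)=\operatorname{Ext}^*_{\mathcal X\times\mathcal X}(\Delta_*\mathcal O,\Delta_*\mathcal O)$ is isomorphic to $H^*_{CR}(\mathcal X,\mathbb C)$ as a graded algebra.

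Theorem B is the complex-analytic form of the multiplicative conjecture of Ginzburg and Kaledin [GK, §1.2]. By GAGA, Theorem C proves [NS, Conjecture 10.7]. Neither theorem requires a resolution to exist.

**Previous results.** Ruan's conjecture was known for particular families:

- Hilbert schemes of K3 and abelian surfaces (Lehn–Sorger, Fantechi–Göttsche, Uribe [LS, FG, Ur]);
- generalized Kummer varieties (Fu–Tian–Vial [FTV]);
- linear quotients $V/G$ (Ginzburg–Kaledin [GK]);
- surfaces (see [FT]) and transversal $A_1$ singularities (Perroni [Pe]).

A motivic result of Nicol covering the hyper-Kummer construction is announced in [FF, Remark 1.3].

Dolgushev and Etingof [DE] proved the additive part of the Ginzburg–Kaledin conjecture for affine quotients. The linear case of the product goes back to Suárez-Álvarez [SA]. The $C^\infty$ study [PPTT] relates the product only to an associated graded of a Chen–Ruan ring. Negron and Schedler [NS] computed an associated graded ring of $HH^*(\mathcal X)$.

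**Method.** Dolgushev, Tamarkin and Tsygan [DTT] prove formality of the Hochschild calculus by a rigidity argument. They use the Cartan calculus and a Morita equivalence to reach a complex of sheaves with cohomology in one degree, where gluing meets no higher obstructions.

Our treatment of twisted sectors has similar features. After quantization, the Hochschild complex of each sector lies in one degree, and the Cartan homotopy formula trivializes it globally (§3). The whole product is then a single cohomology class on $I_2$, which we compute (§4). We extend the quantization to $Y$ (§5), and a Morita equivalence compares the two sides (§6). Approaching Ruan's conjecture through quantization was proposed in [GK]. We do not need the equivalence of categories conjectured there.

## 2. Quantizations

A *star algebra* is a sheaf $\mathcal A$ of $k_0$-algebras with $\mathcal A/\hbar=\mathcal O$ that is locally $\mathcal O[[\hbar]]$, with a bidifferential product and commutator $\hbar\{\,,\}+O(\hbar^2)$. On an orbifold it is equivariant in charts. Isomorphisms are required to induce the identity on $\mathcal O$. As auxiliary spaces we also allow quotients $[M/\Gamma]$ by non-faithful actions.

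Let $\mathsf G(\mathcal A)$ be the sheaf of pairs $(a,f)\in(\rho_*\mathcal A)^\times\times\mathcal O_X$ with $a\equiv e^f \bmod\hbar$. In a small equivariant Darboux chart every star algebra is isomorphic to the Moyal algebra. Conjugation gives a central extension of sheaves on $X$:
$$0\to k_0\to\mathsf G(\mathcal A)\to\mathcal Aut(\mathcal A)\to1.\tag{2}$$
These standard facts follow order by order in $\hbar$ from the Poincaré lemma and averaging.

A *quantization* consists of star algebras $\mathcal A_i$ over an open cover of $X$, isomorphisms $f_{ij}$, and sections $a_{ijl}$ of $\mathsf G(\mathcal A_i)$ such that
$$f_{ij}f_{jl}=\operatorname{Ad}(a_{ijl})f_{il},\qquad a_{ijl}a_{ilm}=f_{ij}(a_{jlm})a_{ijm}.$$
It defines a DQ-algebroid [KS], whose modules are $\mathcal A_i$-modules glued up to the $a_{ijl}$. A single star algebra is a special case. We use three facts.

**(Q1)** By (2), the obstruction to the existence of a quantization lies in $H^3(X,k_0)$. Twisting the $a_{ijl}$ gives a transitive action of $H^2(X,k_0)$ on equivalence classes of quantizations.

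**(Q2)** If $H^2(X,\mathcal O)=0$, every quantization is equivalent to a star algebra. If $H^1(X,\mathcal O)=0$, equivalent star algebras are isomorphic. Indeed, $\mathsf G(\mathcal A)$ has a complete central filtration with quotients $\mathcal O_X$, so the successive obstructions lie in these groups.

**(Q3)** Quantizations exist. For manifolds see [Ko, PS, CH]. For $\mathcal X$, note that $X$ is a rational homology manifold whose singular locus has real codimension at least four. Thus $H^3(X,k_0)$ injects into $H^3(X^{\rm reg},k_0)$, and the obstruction vanishes.

Let $\mathcal A^e=(\mathcal A\boxtimes\mathcal A^{op})[\hbar^{-1}]$, where $\boxtimes$ is the external product of DQ-algebroids. Let $\mathcal C=\Delta_*\mathcal A[\hbar^{-1}]$ be the diagonal module [KS, Chapter 2]. We define
$$\mathcal{HH}(\mathcal A)=(\rho\times\rho)_*R\mathcal End_{\mathcal A^e}(\mathcal C),$$
an algebra object supported on the diagonal $X$. For a global quotient it computes the Hochschild cohomology of the crossed product.

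## 3. Rigidity of the twisted sectors

In a chart $M$ with group $G$ we have $\mathcal C=\bigoplus_g\mathcal C_g$, where $\mathcal C_g=\mathcal A[\hbar^{-1}]g$ is supported on a graph $\Delta_g$. Put
$$\mathcal H_g=R\mathcal Hom_{\mathcal A^e}(\mathcal C_1,\mathcal C_g),$$
a complex on $M^g$. Right translation by $h$ sends $\mathcal C_g$ to $\mathcal C_{gh}$. Composition therefore gives associative products $\mathcal H_g\otimes\mathcal H_h\to\mathcal H_{gh}$.

These complexes globalize as follows. Take an injective resolution $\mathcal I$ of $\mathcal A[\hbar^{-1}]$ over $\Delta^{-1}\mathcal A^e$. Then $\Delta_*\mathcal I$ is an injective resolution of $\mathcal C$. In a chart it equals $\bigoplus\mathcal I_g$, with $\mathcal I_g$ supported on $\Delta_g$. The complexes $\mathcal Hom(\mathcal I_g,\mathcal I_{g'})$ are supported on $\Delta_g\cap\Delta_{g'}$, so they form a complex $\mathcal H$ on $I=\mathcal X\times_{\mathcal X^2}\mathcal X$. We have $\mathcal{HH}(\mathcal A)=q_*\mathcal H$, with product induced by the composition map
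$$e_{3*}(e_1^{-1}\mathcal H\otimes e_2^{-1}\mathcal H)\to\mathcal H.\tag{3}$$

Let $V$ be a symplectic vector space and $K\subset Sp(V)$ a maximal compact subgroup, the unitary group of a quaternionic structure $J$. For $g\in K$ we have $V=V^g\oplus N_g$, where $N_g=\operatorname{im}(1-g)$. Choose a symplectic basis $v_i,w_i$ of $N_g$ and put
$$\nu_g=\det(1-g|_{N_g})^{1/2}\;v_1\wedge w_1\wedge\dots\wedge v_{\ell(g)}\wedge w_{\ell(g)}.$$
The determinant is positive, and we take its positive root. This normalization comes from the appendix to [NS] written with Etingof.

**Lemma 1.** For the Moyal algebra on $V$ we have $\mathcal H_g\cong k_{V^g}[-2\ell(g)]$, generated by the Koszul cocycle $s_g=\nu_g\otimes g$. If $g$ has finite order, then $s_g$ is preserved by every germ of an automorphism of the $k_0$-ringed space $(V,\mathcal A)$ that fixes $0$ and commutes with $g$.

*Proof.* Let $x_i$ be linear coordinates adapted to $V^g\oplus N_g$. The commuting elements $x_i\otimes1-1\otimes x_i$ give a Koszul resolution of $\mathcal C_1$. Hence $\mathcal H_g=\bigwedge V\otimes\mathcal C_g$, with differential $\sum\partial_i\wedge[x_i,-]$.

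Work first over $k_0$. The operators in the $N_g$ directions reduce modulo $\hbar$ to a regular sequence defining $V^g$. Those in the $V^g$ directions are $\hbar\{x_i,-\}$. On polydiscs centred on $V^g$, the subcomplex
$$\textstyle\bigwedge V^g\otimes\mathcal O_{V^g}[[\hbar]]\,s_g\;\cong\;(\Omega^\bullet_{V^g}[[\hbar]],\hbar d)[-2\ell(g)]\tag{4}$$
is therefore quasi-isomorphic to the whole complex: this holds modulo $\hbar$, and both complexes are complete. Inverting $\hbar$ and applying the Poincaré lemma proves the first claim.

The same computation applies to the formal Weyl algebra $\widehat W$. So completion identifies the stalk of $\mathcal H_g$, naturally, with the continuous Hochschild complex $C^\bullet(\widehat W,\widehat Wg)[\hbar^{-1}]$. Give $x_i$ degree 1 and $\hbar$ degree 2. An automorphism of $\widehat W$ commuting with $g$ is the product of a linear symplectic map commuting with $g$ and $\exp(\hbar^{-1}\operatorname{ad}f)$, where $f$ is $g$-invariant of order at least 3.

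The linear factor preserves $\nu_g\otimes g$. Let $L$ be the action of $\hbar^{-1}\operatorname{ad}f$ on cochains. The Cartan homotopy formula says that $\hbar L$ is null-homotopic, the homotopy being insertion of $f$. Since the derivation raises order, $(e^L-1)/L$ converges to a chain map. Thus $e^L-1$ is null-homotopic after inverting $\hbar$. ∎

It follows that the $s_g$ glue to a trivialization of $\mathcal H$. We rescale it by setting
$$\sigma_g=(-\kappa)^{\ell(g)}s_g,$$
where $\kappa\in\mathbb C^\times\hbar$ is a universal constant chosen in Lemma 3. With this trivialization and the Thom isomorphism for $e_3$, the morphism (3) is a class
$$\epsilon\in H^{2r}(I_2,k).$$
The product on $\mathcal{HH}(\mathcal A)$ is given by (1) with $\epsilon$ in place of $e(\mathsf{Ob})$. So Theorem B follows from the equality $\epsilon=e(\mathsf{Ob})$.

For a quantized manifold $M$ with an action of $\Gamma=\langle g,h\rangle$, write $\epsilon_M\in H^{2r}(M^\Gamma,k)$ for the class of $\mathcal H_g\otimes\mathcal H_h\to\mathcal H_{gh}$. The construction has two formal properties.

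- The class $\epsilon$ is preserved by equivalences of quantizations and by representable étale pullback.
- We have $\epsilon_{M\times M'}=\epsilon_M\times\epsilon_{M'}$, and $\epsilon_M=1$ for a trivial action. Indeed, external products respect composition, Koszul resolutions and the $\nu_g$.

## 4. Proof of Theorem B

We first compute $\epsilon$ in models. For the Moyal algebra on $V$, the class $\epsilon(g,h)\in H^{2r}(V^{g,h},k)$ is defined for all $g,h\in K$.

**Lemma 2.** If $N_g\cap N_h=0$, then $N_{gh}=N_g\oplus N_h$ and $\epsilon(g,h)=1$.

*Proof.* Extend the symplectic form $\omega$ to exterior powers by determinants. Then
$$\textstyle\bigwedge^{2\ell(g)}(1-g)=\nu_g\otimes\omega(\nu_g,-).$$
We have $1-gh=(1-g)h+(1-h)$ and $h^{-1}\nu_g\wedge\nu_h=\nu_g\wedge\nu_h$. Consequently
$$\textstyle\bigwedge^{2\ell(g)+2\ell(h)}(1-gh)=(\nu_g\wedge\nu_h)\otimes\omega(\nu_g\wedge\nu_h,-).$$
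Thus $N_{gh}=N_g\oplus N_h$ and $\nu_{gh}=\pm\nu_g\wedge\nu_h$. Each of $\nu_{gh}$ and $\nu_g\wedge\nu_h$ is a positive multiple of $\bigwedge_i(v_i\wedge Jv_i)$ for a quaternionic basis of $N_{gh}$. Invertible quaternionic matrices have positive complex determinant, so the sign is $+$.

Let $W$ be the polynomial Weyl algebra over $k$. Antisymmetrizing normalized Hochschild cochains on linear functions gives a quasi-isomorphism to the Koszul complex, and sends cup products to wedge products. Hence $s_gs_h=s_{gh}$ in $\bigoplus_g HH^*(W,Wg)$. The functor $\mathcal A^e\otimes^L_{W^e}-$ sends $Wg$ to $\mathcal C_g$ and transports this identity to $\mathcal H$. ∎

**Lemma 3.** The constant $\kappa$ can be chosen so that the following holds. Let $E$ be a representation of a finite group $\Gamma=\langle g,h\rangle$. Let $Q$ be the total space of $\mathcal O(1)\otimes E$ over $\mathbb P^m$, where $m\ge2\dim E$. Quantize $M=T^*Q$ by $\hbar$-microdifferential operators. Then $\epsilon_M=e(\mathsf{Ob})$.

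*Proof.* Put $u=c_1(\mathcal O(1))$. Let $a(g)=\sum\theta_j$, where the $e^{2\pi i\theta_j}$, with $0\le\theta_j<1$, are the eigenvalues of $g$ on $E$. Write $\delta a=a(g)+a(h)-a(gh)\in\mathbb Z$, and define $\delta\ell$ likewise. Note that $\ell(g)=\operatorname{codim}Q^g$.

Let $D$ be the sheaf of differential operators on $Q$. Taking kernels identifies the bimodule $Dg$ with the delta module of the graph $\Delta_g\subset Q\times Q$. The Riemann–Hilbert correspondence gives
$$\operatorname{Ext}^*(D,Dg)=\operatorname{Ext}^*(\mathbb C_{\Delta_1},\mathbb C_{\Delta_g})=H^*_{Q^g}(Q)=H^*(\mathbb P^m)\,\tau_g,$$
where $\tau_g$ is the Thom class. Pushforward along the first projection is an $H^*(Q)$-linear ring map from the sum of these groups to $H^*(Q)$. It sends $\tau_g$ to $u^{\ell(g)}$, and it is injective on each summand in degrees at most $2m$. Therefore
$$\tau_g\tau_h=u^{\delta\ell}\tau_{gh}.\tag{5}$$
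Microlocalization sends $Dg$ to $\mathcal C_g$, so (5) also holds in the cohomology of $\mathcal H$.

The comparison of $\tau_g$ with $s_g$ is local. By diagonalization and external products it reduces to $g$ acting on $\mathbb C$ by $\zeta=e^{2\pi i\theta}\ne1$. Then the kernels of $1$ and $g$ are $dy/(y-x)$ and $dy/(y-\zeta^{-1}x)$, and the Koszul resolution of $D$ uses $x-y$ and $\partial_x+\partial_y$.

For a linear form $\lambda(x,y)$ with $\lambda(1,1)=1$, the top Koszul cohomology of $\mathcal O[1/\lambda]/\mathcal O$ is spanned by $1/\lambda$. The shears
$$(x,y)\mapsto\big(x+t(y-x),\,y+t(y-x)\big)$$
preserve the Koszul resolution and permute these forms transitively. So the Thom class is $b/\lambda$, with $b\in\mathbb C^\times$ independent of $\lambda$. Taking $\lambda=(y-\zeta^{-1}x)/(1-\zeta^{-1})$ shows that $\tau_g$ is represented by
$$b(1-\zeta^{-1})\,g=ib\,e^{-\pi i\theta}|1-\zeta|\,g.$$
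Passing from $\partial$ to the Darboux coordinate $\hbar\partial$ contributes a factor $\hbar$. Hence, in general,
$$\tau_g=\kappa^{\ell(g)}e^{-\pi i a(g)}s_g$$
for a universal $\kappa\in\mathbb C^\times\hbar$. With this choice of $\kappa$, equation (5) becomes
$$\sigma_g\sigma_h=u^{\delta a}(-u)^{\delta\ell-\delta a}\sigma_{gh}.$$

Put $n=\dim E^{gh}/E^\Gamma$. The normal bundle of $M^\Gamma$ in $M^{gh}$ has Euler class $u^n(-u)^n$. Restricting the last equation to $M^\Gamma$ gives
$$\epsilon_M\,u^n(-u)^n=u^{\delta a}(-u)^{\delta\ell-\delta a}.$$
Since $\delta\ell\le m$, we may cancel to obtain $\epsilon_M=u^{\delta a-n}(-u)^{\delta\ell-\delta a-n}$.

The rank formula for obstruction bundles [FG, §1] gives $\dim(E\otimes H^1(C,\mathcal O))^\Gamma=\delta a-n$. For $E^*$ it gives $\delta\ell-\delta a-n$. These are the multiplicities of $\mathcal O(1)$ and $\mathcal O(-1)$ in $\mathsf{Ob}$. ∎

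**Lemma 4.** For a finite group acting linearly on $V$, we have $\epsilon_V=e(\mathsf{Ob})$.

*Proof.* Choose $K$ containing the image of the group. If $r>0$, both classes vanish because $V^\Gamma$ is contractible. We show that $\epsilon(g,h)=1$ whenever $g,h\in K$, $h$ has finite order, and $r(g,h)=0$.

Scott's inequality [Sc] says that $r\ge0$ for all pairs in $K$. Put
$$r(g,h,t)=\ell(g)+\ell(h)+\ell(t)+\ell(ght)-\operatorname{codim}V^{g,h,t}.$$
Then $r(g,h,t)-r(g,h)-r(gh,t)$ is the excess dimension of the intersection of $V^{g,h}$ and $V^{gh,t}$ in $V^{gh}$. The same holds for the other bracketing. If $r(g,h,t)=0$, all four pairs therefore have $r=0$, and both intersections are transverse. Associativity then gives the scalar identity
$$\epsilon(g,h)\,\epsilon(gh,t)=\epsilon(g,ht)\,\epsilon(h,t).\tag{6}$$

We induct on $\ell(h)$. If $\ell(h)\ge2$, diagonalize $h$ to write $h=h'h''$, with nontrivial factors of finite order and $N_h=N_{h'}\oplus N_{h''}$. Then $r(g,h',h'')=r(g,h)=0$. The claim follows from (6), Lemma 2 and induction.

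If $\ell(h)\le1$, either Lemma 2 applies or $N_h$ is a quaternionic line in $N_g$. In the latter case $r(g,h)=0$ gives $\ell(gh)=\ell(g)-1$, so $N_g=N_{gh}\oplus N_h$. Then $r(gh,h^{-1},h)=0$, and (6) with Lemma 2 gives $\epsilon(g,h)=\epsilon(h^{-1},h)$. As a representation of $\langle h\rangle$, the space $V$ has the form $E\oplus E^*$. Restricting Lemma 3 to an affine chart of $\mathbb P^m$ gives $\epsilon(h^{-1},h)=1$. ∎

Next we show that $\epsilon$ depends only on the normal bundle of the fixed locus.

**Lemma 5.** Let $M,M'$ be quantized $\Gamma$-manifolds, with $\Gamma=\langle g,h\rangle$ finite. Let $Z,Z'$ be the fixed loci and $N,N'$ their normal bundles. Let $f:\Sigma\to Z$ and $f':\Sigma\to Z'$ be smooth maps from a closed manifold. If $f^*N\cong f'^*N'$ as smooth complex symplectic $\Gamma$-bundles, then $f^*\epsilon_M=f'^*\epsilon_{M'}$.

*Proof.* Embed $\Sigma$ in $\mathbb R^{2n}\subset\mathbb C^{2n}$ and multiply $M$ and $M'$ by $\mathbb C^{2n}$. We may then assume that $f$ and $f'$ are totally real embeddings. Shrink $M'$ so that $Z'$ retracts onto $\Sigma$.

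Quantize $Z$ and $Z'$, and put $M_1=M\times Z'$ and $M_2=Z\times M'$. Both have fixed locus $Z\times Z'$, which contains $\Sigma$ as a compact totally real submanifold. Small invariant tubes around $\Sigma$ in these spaces are Stein.

By the Oka–Grauert principle, the two normal bundles are holomorphically isomorphic near $\Sigma$ as symplectic $\Gamma$-bundles. On the Stein tubes choose holomorphic connections, made invariant by averaging. Their exponential maps give an equivariant biholomorphism between neighbourhoods of $\Sigma$ in $M_1$ and $M_2$. It is the identity on the fixed locus, and matches the symplectic forms on the ambient tangent spaces there. The equivariant Moser argument corrects it to a symplectomorphism.

On a small tube the two quantizations now differ by a class in $H^2(\Sigma,k_0)$, by (Q1). Remove this class by twisting the quantization of $Z'$. Then $\epsilon_{M_1}$ and $\epsilon_{M_2}$ agree on $\Sigma$. By the product property, their restrictions are $f^*\epsilon_M$ and $f'^*\epsilon_{M'}$. ∎

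*Proof of Theorem B.* By Thom's theorem on rational homology, it suffices to check $\epsilon=e(\mathsf{Ob})$ after pullback along smooth maps $\Sigma\to I_2$ from closed connected manifolds. Such a map is a map $\Sigma\to\mathcal X$ with two automorphisms, which generate a finite group $\Gamma$.

Multiply $\mathcal X$ by some $\mathbb C^{2n}$ to make this map an immersion. The Riemannian exponential map gives a representable étale map $[M/\Gamma]\to\mathcal X\times\mathbb C^{2n}$, where $M$ is a normal disc bundle over $\Sigma$. Pull back the complex structure, symplectic form and quantization. This reduces the problem to a map $\Sigma\to M^\Gamma$.

Let $V$ be the fibre of the normal bundle $N$ of $M^\Gamma$. By the splitting principle, after a pullback that is injective on cohomology, the structure group of $N|_\Sigma$ reduces to a maximal torus of the centralizer of $\Gamma$ in $Sp(V)$. Decomposing into weight spaces gives
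$$N|_\Sigma\cong V_0\oplus\bigoplus_j\big(L_j\otimes E_j\oplus L_j^{-1}\otimes E_j^*\big).$$
Here $V_0$ is a constant symplectic representation, the $E_j$ are representations, and the $L_j$ are line bundles.

Each $L_j$ is pulled back from $\mathcal O(1)$ on a large projective space. Lemma 5 therefore compares $M$ with $M'=V_0\times\prod_jT^*Q_j$, where $Q_j$ is the model of Lemma 3 for $E_j$. The equality holds on $M'$ by Lemmas 3 and 4. Since $\mathsf{Ob}$ also depends only on the normal $\Gamma$-bundle, it holds on $\Sigma$. ∎

## 5. Extending a quantization to the resolution

Fix a symplectic resolution $\pi:Y\to X$. It is an isomorphism over $X^{\rm reg}$. For $U\subset X$ open, write $Y_U=\pi^{-1}U$, and let $j:U^{\rm reg}\to U$ be the inclusion.

An *extension* of a star algebra $\mathcal A$ on $\mathcal X|_U$ is a star algebra $\widetilde{\mathcal A}$ on $Y_U$ together with an identification with $\mathcal A$ over $U^{\rm reg}$. By density, an isomorphism of extensions is unique if it exists.

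**Lemma 6.** Every extension satisfies
$$R\pi_*\widetilde{\mathcal A}=j_*(\mathcal A|_{U^{\rm reg}})=\rho_*\mathcal A.$$
Two extensions that are isomorphic as star algebras, locally on $U$, are isomorphic as extensions.

*Proof.* Take $U$ Stein. Quotient singularities are rational, so $H^{>0}(Y_U,\mathcal O)=0$. By completeness, $H^{>0}(Y_U,\widetilde{\mathcal A})=0$, and $H^0(Y_U,\widetilde{\mathcal A})$ surjects onto $\mathcal O(Y_U)=\mathcal O(U^{\rm reg})$. Successive approximation shows that every section over $U^{\rm reg}$ extends to $Y_U$. The second equality is Hartogs' theorem in a chart.

An isomorphism between the star algebras underlying two extensions induces an automorphism of $\mathcal A|_{U^{\rm reg}}$, hence of $\mathcal A$ by Hartogs' theorem. By (2), this automorphism is locally conjugation by a unit of $\rho_*\mathcal A=\pi_*\widetilde{\mathcal A}$. Correcting by that unit gives local isomorphisms of extensions. They glue by uniqueness. ∎

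Let $X^\circ\subset X$ consist of the points whose stabilizer has fixed space of codimension at most two. Its complement has codimension at least four.

The set $\pi^{-1}(X\setminus X^\circ)$ has codimension at least two. To see this, let $B$ be a chart and consider the normalization of the main component of $Y\times_XB$. It is finite over an open part of $Y$, and the two pulled-back symplectic forms agree on its smooth locus. The form has rank $d-2$ on any divisor of $Y$, so the image of that divisor in $X$ has dimension at least $d-2$.

Near a singular point, $X^\circ$ has a Darboux chart $(\mathbb C^2/\Gamma)\times\mathbb C^{d-2}$ with $\Gamma\subset SL_2$. The Hamiltonian flows of the coordinates on $\mathbb C^{d-2}$ identify $Y$ locally with a product $S\times\mathbb C^{d-2}$. Here $S$ is a symplectic resolution of $\mathbb C^2/\Gamma$, hence the minimal one.

We use the following classification, applied to $\mathbb C^2/\Gamma$.

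> **Theorem** ([BK]; [Lo, §3, Theorem 3.4]). The graded algebraic quantizations $\mathcal S_\lambda$ of $S$ are naturally indexed by $\lambda\in H^2(S,\mathbb C)$. Taking global sections gives a bijection from Weyl group orbits in $H^2(S,\mathbb C)$ to isomorphism classes of filtered quantizations of $\mathbb C[x,y]^\Gamma$.

Consider the orbit corresponding to the $\Gamma$-invariants of the Weyl algebra. It contains a unique $\lambda$ whose pairings with all exceptional curves are nonnegative in the lexicographic order on $\mathbb C=\mathbb R^2$. The normalizer of $\Gamma$ in $SL_2$ preserves this orbit and permutes the curves. It therefore fixes $\lambda$ and the isomorphism class of $\mathcal S_\lambda$.

The filtered isomorphism given by the theorem respects parity, because $\mathbb C[x,y]^\Gamma$ has no Poisson derivations of negative degree. So it induces an isomorphism of Rees algebras with $\deg\hbar=2$. Complete, localize and analytify; the last step is possible because the products and isomorphisms are given by differential operators. This makes $\mathcal S_\lambda$ an extension of the Moyal algebra on $[\mathbb C^2/\Gamma]$.

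Let $\mathcal T$ be the external product of $\mathcal S_\lambda$ with the Moyal algebra of $\mathbb C^{d-2}$.

**Lemma 7.** The isomorphism class of the germ of $\mathcal T$ along an exceptional fibre does not depend on the Darboux chart.

*Proof.* Translations of $\mathbb C^{d-2}$ preserve $\mathcal T$. A change of centred chart lifts to a germ $\phi$ of a symplectomorphism of $\mathbb C^d$ normalizing $\Gamma$. Its linear part lies in $N_{SL_2}(\Gamma)\times Sp_{d-2}$ and preserves the class of $\mathcal T$. We may thus assume that the linear part is the identity.

Then $\phi$ commutes with $\Gamma$, and $\phi_t(v)=t^{-1}\phi(tv)$ joins the identity to $\phi$. This path is the flow of invariant Hamiltonians $H_t$. Their flow on $Y$ exists near the fibre for $0\le t\le1$, because $\pi$ is proper.

By Lemma 6, each $H_t$, viewed in the Moyal algebra, is a section of $\mathcal T$. Its coefficients depend holomorphically on $t$ off the exceptional divisor, hence everywhere by Cauchy's formula. Integrating the derivations $\hbar^{-1}[H_t,-]$ along the flow, order by order in $\hbar$, gives $\phi^*\mathcal T\cong\mathcal T$. ∎

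Call an extension *standard* if it is isomorphic to $\mathcal T$ near each exceptional fibre over $X^\circ$.

**Proposition 8.** Every star algebra on $\mathcal X|_U$ has a standard extension, unique up to unique isomorphism.

*Proof.* Over $U^\circ=U\cap X^\circ$, standard extensions exist locally by the Moyal normal form. They are unique by Lemmas 6 and 7, so they glue to an extension $\widetilde{\mathcal A}^\circ$ on $Y_{U^\circ}$.

A star algebra on $Y_U$ is the direct image of its restriction to $Y_{U^\circ}$, by Hartogs' theorem. This proves uniqueness, and reduces existence to the case $U=B/G$ with $B$ a ball.

The complement of $Y_{U^\circ}$ has codimension at least two, so $H^2(Y_U,k_0)\to H^2(Y_{U^\circ},k_0)$ is onto. By (Q1) and (Q3), some quantization of $Y_U$ restricts to one equivalent to $\widetilde{\mathcal A}^\circ$. Since $H^2(Y_U,\mathcal O)=0$, it is represented by a star algebra.

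Let $B^\circ\subset B$ be the preimage of $U^\circ$. Its complement has codimension at least four, so Scheja's extension theorem gives
$$H^1(Y_{U^\circ},\mathcal O)=H^1(U^\circ,\mathcal O)=H^1(B^\circ,\mathcal O)^G=0.$$
By (Q2), the restriction of our star algebra is isomorphic to $\widetilde{\mathcal A}^\circ$. ∎

This use of codimension four follows Namikawa's and Losev's treatment of deformations of symplectic singularities; see [Lo].

## 6. Proof of Theorem A

Choose a quantization $\mathcal A=(\mathcal A_i,f_{ij},a_{ijl})$ of $\mathcal X$. Proposition 8 extends the $\mathcal A_i$ and $f_{ij}$ to $Y$, and Lemma 6 extends the $a_{ijl}$. The cocycle identities hold by density. We obtain a quantization $\widetilde{\mathcal A}$ of $Y$, with diagonal module $\widetilde{\mathcal C}$.

Apply Lemma 6 to $\pi$ and to the symplectic resolution $\pi\times\pi$. Proper pushforward commutes with inverting $\hbar$, so
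$$\mathcal B^e:=(\rho\times\rho)_*\mathcal A^e=(\pi\times\pi)_*\widetilde{\mathcal A}^e,\qquad
\mathcal B:=(\rho\times\rho)_*\mathcal C=R(\pi\times\pi)_*\widetilde{\mathcal C}.$$

**Step 1: Morita equivalence.** The functor $(\rho\times\rho)_*$ is an equivalence from $\mathcal A^e$-modules to $\mathcal B^e$-modules over every open subset of $X\times X$.

To check this, let $H$ be the stabilizer of a point, $R$ the stalk of $\mathcal A^e$ in a chart, and $e$ the averaging idempotent of $H$. On stalks, the functor and its left adjoint are $P\mapsto eP$ and $P'\mapsto R\otimes_{R^H}P'$. They are inverse equivalences if $e$ generates the unit ideal of $R\rtimes H$. This ring contains $W\rtimes H$, where $W$ is a Weyl algebra over $k$. Since $H$ acts faithfully, it acts on the simple ring $W$ by outer automorphisms. So $W\rtimes H$ is simple [Mo], and $e$ generates the unit ideal.

Together with Theorem B, this gives
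$$R\mathcal End_{\mathcal B^e}(\mathcal B)\cong\mathcal{HH}(\mathcal A)\cong\mathcal{CR}_k.$$
The algebra $\mathcal F=R\pi_*k_Y$ acts $\mathcal B^e$-linearly on $R(\pi\times\pi)_*\widetilde{\mathcal C}$ by cup product. This action defines a unital morphism of algebra objects
$$\alpha:\mathcal F\to\mathcal{CR}_k.$$

**Step 2: injectivity.** The dualizing complex of $X$ is $k_X[2d]$. Hence $\operatorname{Hom}(\mathcal F,k_X)=H^0(Y,k)=k$, spanned by the trace map.

Let $t:\mathcal{CR}_k\to k_X$ be the projection onto the untwisted sector. Then $t\alpha$ is the trace, since the two agree over $X^{\rm reg}$. As $\alpha$ is multiplicative, the Verdier duality isomorphism of $\mathcal F$ factors as
$$\mathcal F\xrightarrow{\alpha}\mathcal{CR}_k\to R\mathcal Hom(\mathcal{CR}_k,k_X)\to R\mathcal Hom(\mathcal F,k_X).$$
Thus $\alpha$ is split injective.

**Step 3: surjectivity.** The stalk of $\mathcal{CR}_k$ at $x$ lies in even degrees. Its dimension is the number of conjugacy classes of the stabilizer $G_x$. By the numerical McKay correspondence [Ba, DL], this number equals $\chi(\pi^{-1}x)$.

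For non-algebraic $Y$ the same equality holds, because both numbers compute the local stringy Euler number of $(X,x)$. That invariant is independent of the resolution by weak factorization for analytic germs [AT].

So the cokernel of $\alpha$ on stalk cohomology lies in even degrees and has Euler characteristic zero. It vanishes, and $\alpha$ is an isomorphism.

**Step 4: coefficients.** Both algebra objects are defined over $\mathbb Q$. The field $k$ has the cardinality of the continuum, so it embeds in $\mathbb C$ as an abstract field. Extending scalars along an embedding proves Theorem A. ∎

**Corollary.** If $\mathcal X$ and $Y$ are projective, the isomorphism of Theorem A and its inverse are induced by algebraic cycles with complex coefficients. Thus the motivic hyperkähler resolution conjecture of [FTV] holds modulo homological equivalence.

*Proof.* Let $I_g$ be a component of $I$. Morphisms in either direction between $R\pi_*\mathbb C$ and $q_*\mathbb C_{I_g}[-2\ell]$ are given by classes in $H^{BM}_{2d-2\ell}(Y\times_XI_g)$. The fibre product is isotropic for the difference of the symplectic forms, so it has dimension at most $d-\ell$. This homology group is therefore spanned by fundamental classes of components. ∎

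We make no claim about the Chow-theoretic form of that conjecture.

## 7. Proof of Theorem C

We show that each of the two algebras degenerates to the other.

Since $\mathcal X$ is compact Kähler, $H^2(X,\mathbb C)\to H^2(X,\mathcal O)$ is onto. The successive obstructions in (Q2) can therefore be removed by twisting, and $\mathcal X$ carries a star algebra $\mathcal A$. Let $\Lambda$ be its Hochschild cohomology algebra over $k_0$, defined as in §2 without inverting $\hbar$.

**The lattice $\Lambda$.** Fix a component $I_g$ of $I$, and put $H=H^*(I_g,\mathbb C)$. Let $\mathcal K$ be the $k_0$-version of $\mathcal H[2\ell]$ on $I_g$, represented by a complex of $\hbar$-torsion-free sheaves. By (4), it is locally quasi-isomorphic to $(\Omega^\bullet[[\hbar]],\hbar d)$, and its zeroth cohomology sheaf is $k_0s_g$.

The cohomology sheaves of $\mathcal K/\hbar$, with the Bockstein differential, form the de Rham complex globally. Indeed, the local identifications are $\mathcal O$-linear, commute with the differentials, and send $s_g$ to $1$. These properties determine them.

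We use the décalage construction (compare [BO, §8]). For $p\ge0$, define a subcomplex $\mathcal L_p\subset\mathcal K$ by
$$\mathcal L_p^n=\{x\in\hbar^{\max(p,n)}\mathcal K^n:\ dx\in\hbar^{\max(p,n+1)}\mathcal K^{n+1}\}.$$
Its $n$-th cohomology sheaf is that of $\mathcal K$ for $n\le p$, and the quotient of that sheaf by the kernel of $\hbar$ for $n>p$. So the construction respects quasi-isomorphisms, and the local model gives
$$\mathcal L_0\simeq k_0s_g,\qquad \mathcal L_d\simeq\hbar^d\mathcal K,\qquad \mathcal L_p/\hbar\mathcal L_{p-1}\simeq\Omega^{\ge p}\quad(p\ge1).$$
The last map sends $x$ of degree $n\ge p$ to the class of $\hbar^{-n}x$. It is compatible with the analogous map $\mathcal L_0/\hbar\simeq\Omega^\bullet$.

By Hodge theory, $H^*(\Omega^{\ge p})=F^pH$ injects into $H$. We claim, by induction on $p$, that $H^*(\mathcal L_p)$ injects into $H^*(\mathcal L_0)=H[[\hbar]]$ and that
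$$0\to H^*(\mathcal L_{p-1})\xrightarrow{\hbar}H^*(\mathcal L_p)\to F^pH\to0$$
is exact. The injectivity for $p-1$ makes the first arrow injective, which gives exactness. Comparing with $0\to H[[\hbar]]\xrightarrow{\hbar}H[[\hbar]]\to H\to0$ then gives injectivity for $p$.

Choose a basis $v_i\in H^{p_i,q_i}$ of $H$, and lifts $\tilde v_i=v_i+O(\hbar)$ in $H^*(\mathcal L_{p_i})$. The exact sequences show that $H^*(\mathcal L_p)$ has basis $\hbar^{\max(p-p_i,0)}\tilde v_i$. Taking $p=d$, we see that $H^*(\mathcal K)$ is free with basis $\hbar^{-p_i}\tilde v_is_g$.

Now take all sectors together, and recall that $\sigma_g\in\mathbb C^\times\hbar^{\ell(g)}s_g$. Theorem B identifies $\Lambda$ with a $k_0$-subalgebra of $H^*_{CR}(\mathcal X,\mathbb C)\otimes k$ having basis
$$b_i=\hbar^{-w_i}\tilde v_i,\qquad w_i=p_i+\ell(g).$$
Since $\Lambda$ is torsion-free, reduction modulo $\hbar$ gives an algebra isomorphism $\Lambda/\hbar\cong HH^*(\mathcal X)$.

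**The two degenerations.** Put $A=H^*_{CR}(\mathcal X,\mathbb C)$ and $B=HH^*(\mathcal X)$. Consider the variety of graded algebra structures on their common graded vector space, with the action of graded changes of basis. The family $\Lambda$ shows that $B$ lies in the closure of the orbit of $A$.

Let $c_{ij}^m$ be the structure constants of $A$ in the basis $v_i$. The product (1) respects the age-shifted Hodge decomposition, so $c_{ij}^m=0$ unless $w_m=w_i+w_j$. In $\Lambda$ we have
$$b_ib_j=\sum_m\hbar^{w_m-w_i-w_j}\big(c_{ij}^m+O(\hbar)\big)b_m.$$
Modulo $\hbar$, the coefficient of $b_m$ vanishes if $w_m>w_i+w_j$, and equals $c_{ij}^m$ if $w_m=w_i+w_j$. The weights therefore define an increasing multiplicative filtration on $B$ with associated graded algebra $A$. Hence $A$ lies in the closure of the orbit of $B$.

The two orbits have the same closure, and each is open and dense in it. They coincide, so $A\cong B$. ∎

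## References

- [AT] D. Abramovich, M. Temkin, *Functorial factorization of birational maps for qe schemes in characteristic 0*, Algebra Number Theory 13 (2019).
- [Ba] V. Batyrev, *Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs*, J. Eur. Math. Soc. 1 (1999).
- [BK] R. Bezrukavnikov, D. Kaledin, *Fedosov quantization in algebraic context*, Mosc. Math. J. 4 (2004).
- [BO] P. Berthelot, A. Ogus, *Notes on Crystalline Cohomology*, Princeton, 1978.
- [CH] D. Calaque, G. Halbout, *Weak quantization of Poisson structures*, J. Geom. Phys. 61 (2011).
- [CR] W. Chen, Y. Ruan, *A new cohomology theory of orbifold*, Comm. Math. Phys. 248 (2004).
- [DE] V. Dolgushev, P. Etingof, *Hochschild cohomology of quantized symplectic orbifolds and the Chen–Ruan cohomology*, arXiv:math/0410562.
- [DL] J. Denef, F. Loeser, *Motivic integration, quotient singularities and the McKay correspondence*, Compositio Math. 131 (2002).
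- [DTT] V. Dolgushev, D. Tamarkin, B. Tsygan, *Formality of the homotopy calculus algebra of Hochschild (co)chains*, arXiv:0807.5117.
- [FF] S. Floccari, L. Fu, *The hyper-Kummer construction*, arXiv:2607.07528.
- [FG] B. Fantechi, L. Göttsche, *Orbifold cohomology for global quotients*, Duke Math. J. 117 (2003).
- [FT] L. Fu, Z. Tian, *Motivic multiplicative McKay correspondence for surfaces*, arXiv:1709.01714.
- [FTV] L. Fu, Z. Tian, C. Vial, *Motivic hyper-Kähler resolution conjecture, I*, Geom. Topol. 23 (2019).
- [GK] V. Ginzburg, D. Kaledin, *Poisson deformations of symplectic quotient singularities*, Adv. Math. 186 (2004).
- [Ko] M. Kontsevich, *Deformation quantization of algebraic varieties*, Lett. Math. Phys. 56 (2001).
- [KS] M. Kashiwara, P. Schapira, *Deformation quantization modules*, Astérisque 345 (2012).
- [Lo] I. Losev, *Deformations of symplectic singularities and orbit method for semisimple Lie algebras*, Selecta Math. 28 (2022), arXiv:1605.00592.
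- [LS] M. Lehn, C. Sorger, *The cup product of Hilbert schemes for K3 surfaces*, Invent. Math. 152 (2003).
- [Mo] S. Montgomery, *Fixed Rings of Finite Automorphism Groups of Associative Rings*, Lecture Notes in Math. 818, 1980.
- [NS] C. Negron, T. Schedler, *The Hochschild cohomology ring of a global quotient orbifold*, arXiv:1809.08715.
- [Pe] F. Perroni, *Chen–Ruan cohomology of ADE singularities*, arXiv:math/0605207.
- [PPTT] M. Pflaum, H. Posthuma, X. Tang, H.-H. Tseng, *Orbifold cup products and ring structures on Hochschild cohomologies*, arXiv:0706.0027.
- [PS] P. Polesello, P. Schapira, *Stacks of quantization-deformation modules on complex symplectic manifolds*, Int. Math. Res. Not. (2004).
- [Ru] Y. Ruan, *Cohomology ring of crepant resolutions of orbifolds*, arXiv:math/0108195.
- [SA] M. Suárez-Álvarez, *Algebra structure on the Hochschild cohomology of the ring of invariants of a Weyl algebra under a finite group*, J. Algebra 248 (2002).
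- [Sc] L. Scott, *Matrices and cohomology*, Ann. of Math. 105 (1977).
- [Ur] B. Uribe, *Orbifold cohomology of the symmetric product*, arXiv:math/0109125.
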